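\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sq}{\mathsf{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\gE}{\gamma_{\mathrm{E}}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Third order term of cover time and exact free energy\\ for two-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first two terms of the cover time of a two-dimensional discrete torus were found by Dembo, Peres, Rosen, and Zeitouni and by Abe. We compute the third term of its expectation as an explicit function of the shape of the torus, up to one universal additive constant. As a consequence, the hexagonal torus is asymptotically the fastest to cover. The main step is an exact formula for the expected logarithm of the total mass of subcritical and critical Gaussian multiplicative chaos on every flat torus.
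\end{abstract}

\section{Introduction}

Let $\Lambda_n$ be a sublattice of $\Z^2$ of index $n^2$, where $n$ need not be an integer. We write $\tau_{\rm cov}(\Lambda_n)$ for the number of steps that simple random walk (SRW) needs to visit every vertex of $V_n:=\Z^2/\Lambda_n$. For the square torus $\Lambda_n=n\Z^2$, Dembo, Peres, Rosen, and Zeitouni \cite{DPRZ} found the leading term. Abe \cite{Abe} found the second term, after work of Ding \cite{Di} and of Belius and Kistler \cite{BK}. Tightness was proved for Brownian motion on the sphere in \cite{BRZ}. Limit laws are now known for wired planar domains (Louidor and Saglietti \cite{LS}), for Brownian motion on the torus (Dembo, Rosen, and Zeitouni \cite{DRZ}), and for the discrete square torus (Zhou \cite{Zh}). The last result states that
\begin{equation}\label{eq:zhou}
\frac{\tau_{\rm cov}(n\Z^2)}{\frac2\pi n^2\log n}-2\log n+\log\log n\ \Longrightarrow\ \cG+\log Z+\text{const},
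\end{equation}
where $\cG$ is a standard Gumbel variable and $Z$ is the total mass of a critical Gaussian multiplicative chaos. The law of $Z$ is not explicit. Thus a theorem of this form does not say which of two tori with equally many vertices is covered sooner, or by how much.

We answer this question by computing $E\log Z$. For a lattice $\Lambda\subset\R^2$ of covolume one, set
\begin{equation}\label{eq:H}
\Theta_\Lambda(t):=\sum_{v\in\Lambda}e^{-\pi t|v|^2},\qquad
\cH(\Lambda):=2\int_1^\infty\frac{\Theta_\Lambda(t)-1}{1+t}\,dt .
\end{equation}

\begin{theorem}\label{thm:cover}
There is a universal constant $c_\star\in\R$ such that, whenever $n\to\infty$ and $\Lambda_n/n\to\Lambda$ (that is, suitable bases converge),
\[
E\,\tau_{\rm cov}(\Lambda_n)=\frac2\pi n^2\log n\,\Bigl(2\log n-\log\log n+c_\star+\cH(\Lambda)+o(1)\Bigr).
\]
\end{theorem}

Montgomery \cite{Mo} proved that, for each $t>0$, the hexagonal lattice is the only minimizer of $\Theta_\Lambda(t)$ up to rotation. This gives the following.

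\begin{cor}
Let $\Lambda_n,\Lambda_n'$ have index $n^2$. Suppose that $\Lambda_n'/n$ converges to a hexagonal lattice $\Lambda'$ and $\Lambda_n/n$ to a lattice $\Lambda$ which is not hexagonal. Then
\[
\lim_{n\to\infty}\frac{E\,\tau_{\rm cov}(\Lambda_n)-E\,\tau_{\rm cov}(\Lambda_n')}{\frac2\pi n^2\log n}=\cH(\Lambda)-\cH(\Lambda')>0 .
\]
\end{cor}

Numerically, $\cH\approx0.0391$ for the hexagonal torus, $\cH\approx0.0493$ for the square torus, and $\cH\approx0.211$ for the rectangular torus of aspect ratio $2$.

We now state the formula behind Theorem \ref{thm:cover}. Let $X$ be the Gaussian free field (GFF) of zero average on $\T_\Lambda:=\R^2/\Lambda$, with covariance $G(x,x')=-\log|x-x'|+O(1)$. Let $X_\varepsilon$ be its circle averages. The chaos measures are the limits in probability
\begin{equation}\label{eq:gmc}
\mathcal M_\gamma:=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma X_\varepsilon(x)}dx\quad(0<\gamma<2),\qquad
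Z_\Lambda:=\lim_{\gamma\uparrow2}\frac{\mathcal M_\gamma}{2-\gamma}.
\end{equation}
The second limit exists and is a constant multiple of the usual critical chaos \cite{APS,Po}. Let $\gE$ be Euler's constant.

\begin{theorem}\label{thm:gmc}
For every $\Lambda$ of covolume one and every $\gamma\in(0,2)$, with $\beta:=\gamma^2/4$,
\begin{equation}\label{eq:sub}
\begin{aligned}
E\log\mathcal M_\gamma(\T_\Lambda)={}&\int_0^\infty\Bigl(\Theta_\Lambda(t)-1-\frac1t\Bigr)\frac{\beta\,dt}{1+\beta t}\\
&+\log\frac{\Gamma(1+\beta)}{\Gamma(1-\beta)}+\beta\bigl(\gE-\log(\pi\beta)\bigr).
\end{aligned}
\end{equation}
At criticality,
\begin{equation}\label{eq:crit}
E\log Z_\Lambda(\T_\Lambda)=\cH(\Lambda)+\gE-\log4\pi .
\end{equation}
\end{theorem}

\begin{rem}\rm
Theorem \ref{thm:gmc} has no undetermined constant. In Theorem \ref{thm:cover} we obtain $c_\star=\log\kappa+2\gE-\log4\pi$, where $\kappa$ is the lattice constant of \cite{LS} recalled in Lemma \ref{lem:LS}. We do not evaluate $\kappa$. It cancels when two tori are compared.
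\end{rem}

\begin{rem}\rm
By (\ref{eq:sub}), the free energies $\gamma^{-1}E\log\mathcal M_\gamma$ of two tori differ by
\[
\int_0^\infty\frac{\Theta_\Lambda(t)-\Theta_{\Lambda'}(t)}{4/\gamma+\gamma t}\,dt .
\]
Since $\Theta_\Lambda(1/t)=t\Theta_\Lambda(t)$, this expression is invariant under $\gamma\mapsto4/\gamma$. It is a two-dimensional instance of the duality proposed by Fyodorov, Le Doussal, and Rosso \cite{FLR}. As a check, one can expand both sides of (\ref{eq:sub}) formally in $\beta$. Equality at order $\beta^3$ is Zagier's identity $D_3=E_3+\zeta(3)$ for modular graph functions; see \cite{DGV}.
\end{rem}

The paper is organized as follows. In Section \ref{sec:red} we reduce Theorem \ref{thm:cover} to (\ref{eq:crit}) and two propositions, and collect tools for excursions.

In Section \ref{sec:free} we prove Theorem \ref{thm:gmc}. We take the bootstrap formula of Guillarmou, Kupiainen, Rhodes, and Vargas \cite{GKRV} for the Liouville one-point function and let the weight of the insertion tend to zero. Both sides have a pole, and the next coefficient contains $E\log\mathcal M_\gamma$. The conformal block is explicit to this order, and the result can be summed to a theta integral. The use of Liouville theory to compute laws of chaos goes back to work such as Remy's \cite{Re}. Our computation was guided by the description of the Liouville spectrum through the reflection amplitude \cite{ZZ}. For one-dimensional analogues, see \cite{CMY}.

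In Section \ref{sec:subset} we transfer the theorem of \cite{LS} from wired domains to tori of any shape. We use a decomposition into many small cells, as Bramson, Ding, and Zeitouni \cite{BDZ} did for the GFF. Sections \ref{sec:length} and \ref{sec:tail} treat the change of clock and uniform integrability. We do not use (\ref{eq:zhou}).

We write $L:=\log n$. The letters $c,C$ denote positive constants that do not depend on $n$. Set $\sq:=(0,1)^2$ and $\sq^\delta:=[\delta,1-\delta]^2$. For an open set $D$ put $D_n:=\{x\in\Z^2:{\rm dist}(x/n,D^c)>1/n\}$, and for a closed set $S$ put $S_n:=nS\cap\Z^2$. A \emph{polygonal set} is a finite union of closed polygons. Corners and side lengths of lattice squares are rounded without comment. We use standard facts on SRW and Green functions \cite{LL}, and on the GFF and its chaos \cite{BP}.

\section{Chaos measures and excursions}\label{sec:red}

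For a bounded simply connected polygon $D$, define $Z_D$ by (\ref{eq:gmc}) from the Dirichlet GFF $X_D$. Up to a universal factor, this is the measure of Biskup and Louidor \cite{BL}; see \cite{Po}. Almost surely it is finite, charges every open set, and does not charge a given Lebesgue null set. Dilating $D$ by $r$ multiplies the measure by $r^4$ in law. If $D'\supset D$ is a domain or a torus, then on $D$,
\begin{equation}\label{eq:GM}
X_{D'}=X_D+\Phi,\qquad Z_{D'}=e^{2\Phi}Z_D,
\end{equation}
where $\Phi$ is harmonic and independent of $X_D$.

By \cite[Section 2]{BL}, there is a bounded continuous $\varrho>0$ on $\sq$ such that $E[Z_\sq(A)e^{-\lambda Z}]\sim\log(1/\lambda)\int_A\varrho$ as $\lambda\downarrow0$, for every open $A\subset\sq$. Here $Z:=Z_\sq(\sq)$. Integration in $\lambda$ gives $E(1-e^{-\lambda Z})\sim\lambda\log(1/\lambda)\int\varrho$. Using this at $\lambda$ and $2\lambda$, we get $E(1-e^{-\lambda Z})^2=o(\lambda\log(1/\lambda))$. Let $g$ be positive and continuous on a polygonal set $S\subset\sq$, and put $Y:=\int_Sg\,dZ_\sq$. Then
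\begin{equation}\label{eq:tail}
E[1-e^{-\lambda Y}]\ \sim\ E\Bigl[\frac YZ(1-e^{-\lambda Z})\Bigr]\ \sim\ \lambda\log\frac1\lambda\int_Sg\varrho ,
\end{equation}
because both integrands equal $\lambda Ye^{-\lambda Z}+O((1-e^{-\lambda Z})^2)$.

From now on walks run in continuous time, with jump rates equal to the conductances. Lattice edges have conductance one. We use two kinds of networks with a root $\rho$. The \emph{wired network} of $D$ is obtained by contracting $\Z^2\setminus D_n$ to $\rho$. Probabilities for it are written $P_D$.

The second network gives the torus a root without changing the walk; the construction is a form of Nummelin splitting. Let $\mathsf P$ be a closed fundamental parallelogram of $\Lambda$ centered at $0$. Call a polygonal set $S$ \emph{small} if it lies in a translate $D$ of $(1-\eta)\,{\rm int}\,\mathsf P$ for some $\eta>0$. For large $n$, the set $D_n$ embeds in $V_n$. Fix a closed square of the torus disjoint from $\overline D$, and let $W\subset V_n$ be its lattice version. Let $F$ be the middle third of one side of the outer boundary of $W$.

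The walk watched outside $W$ has the additional conductances
\[
\mathsf k(x,y):=\sum_{z\in W,\,z\sim x}P_z[\text{the walk leaves $W$ at }y].
\]
The usual Poisson kernel bound gives $\mathsf k\ge c_0|F|^{-2}$ on $F\times F$ for some $c_0>0$. Subtract $c_0|F|^{-2}$ from $\mathsf k$ on $F\times F$, and join each $x\in F$ to a new vertex $\rho$ by the conductance $c_0/|F|$. This is the \emph{torus network}. Its walk, watched off $\rho$, is the SRW on $V_n$ watched off $W$. Completing the square in the energy shows that its GFF pinned at $\rho$ is
\begin{equation}\label{eq:field}
\varphi(x)=\varphi^{V_n}(x)-\frac1{|F|}\sum_{y\in F}\varphi^{V_n}(y)+c_0^{-1/2}\zeta ,
\end{equation}
where $\varphi^{V_n}$ is the zero average GFF on $V_n$ and $\zeta$ is an independent standard normal variable. Hence its Green function satisfies
\begin{equation}\label{eq:green}
G_N(x,x)=\frac L{2\pi}+O(1),\qquad\sum_yG_N(x,y)\le Cn^2 .
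\end{equation}

In either network start the walk at $\rho$. Let $\sigma_S$ be the time spent at $\rho$ before $S_n$ is covered, and set
\begin{equation}\label{eq:level}
M_S:=\sqrt{16\pi\sigma_S}-4L+\log L,\qquad a_n(u):=\frac{4L-\log L+u}{\sqrt{8\pi}} .
\end{equation}
Thus $M_S\le u$ if and only if $\sigma_S\le a_n(u)^2/2$.

\begin{prop}\label{prop:law}
Let $S$ be small. In the torus network, the following hold.\\
(i) There is a centered Gaussian variable $\xi$, defined jointly with $X$, such that for every $u\in\R$,
\[
P[M_S\le u]\to E\exp\bigl(-\kappa e^{-u}e^{2\xi}Z_\Lambda(S)\bigr).
\]
(ii) $\limsup_nE[M_S^2]<\infty$.
\end{prop}

Let $\tau_S$ be the number of steps that SRW on $V_n$ needs to cover $S_n$. Let $E_{\rm unif}$ refer to the uniform starting point.

\begin{prop}\label{prop:clock}
For small $S$, we have $E_{\rm unif}\,\tau_S=4n^2E\sigma_S+O(n^2)$.
\end{prop}

These are proved in Sections \ref{sec:subset}, \ref{sec:length} and \ref{sec:tail}.

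\medskip\noindent
{\it Proof of Theorem \ref{thm:cover} via (\ref{eq:crit}) and Propositions \ref{prop:law}, \ref{prop:clock}.}
By (\ref{eq:level}),
\[
\sigma_S=\frac L{2\pi}(2L-\log L+M_S)+\frac{(M_S-\log L)^2}{16\pi}.
\]
The limit law of $M_S$ is that of $\cG+\log(\kappa Z_\Lambda(S))+2\xi$, and the means converge. Therefore $\log Z_\Lambda(S)$ is integrable and
\begin{equation}\label{eq:meanS}
\frac{E_{\rm unif}\,\tau_S}{\frac2\pi n^2L}=2L-\log L+\gE+\log\kappa+E\log Z_\Lambda(S)+o(1).
\end{equation}
Put $S:=(1-\delta)\mathsf P$ and $S^0:=\frac14\mathsf P$. The two midlines of $\mathsf P$ cut the closure of $(1+\delta)\mathsf P\setminus S$ into closed pieces $C_1,\dots,C_4$. For small $\delta$, the sets $S$, $S^0$, $S^0\cup C_j$ are small. For large $n$, the lattice versions of $S,C_1,\dots,C_4$ project onto all of $V_n$. Hence
\[
0\le\tau_{\rm cov}-\tau_S\le\sum_{j=1}^4(\tau_{S^0\cup C_j}-\tau_{S^0}).
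\]
By (\ref{eq:meanS}), the mean of the right side divided by $\frac2\pi n^2L$ converges to
\[
\sum_jE\log\frac{Z_\Lambda(S^0\cup C_j)}{Z_\Lambda(S^0)}.
\]
This tends to $0$ as $\delta\downarrow0$, by dominated convergence. Also $E\log Z_\Lambda(S)$ increases to $E\log Z_\Lambda(\T_\Lambda)$. Since the law of $\tau_{\rm cov}$ does not depend on the starting point, (\ref{eq:crit}) finishes the proof. \qed

Our only input on cover times is the following form of the main result of \cite{LS}.

\begin{lem}[{\cite[Section 1.1]{LS}}]\label{lem:LS}
There is a universal $\kappa>0$ with the following property. Let $D$ be a bounded simply connected polygon. Let $T$ and $x_n$ be the cover time and the last visited vertex of its wired network. Then
\[
\Bigl(\frac{2\pi T}{|D_n|L}-2L+\log L,\ \frac{x_n}n\Bigr)\Longrightarrow\bigl(\cG+\log(\kappa Z_D(D))+\xi_D,\ x_D\bigr).
\]
Here $\xi_D$ is coupled with $Z_D$ and has the law of twice the average of $X_D$ over $D$. Given $(Z_D,\xi_D)$, the variables $\cG$ and $x_D$ are independent, $\cG$ is standard Gumbel, and $x_D$ has law $Z_D/Z_D(D)$.
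\end{lem}

We need two lemmas on excursions with nonconstant boundary data. Let $D$ be a finite union of disjoint open parallelograms, and let $h\ge0$ be a function on $\partial D_n$. Let $\nu_{x,y}$ be the measure on paths that step from $x$ into $D_n$, with weight one for each edge, and then follow SRW until they exit at $y$. Consider the Poisson process with intensity $\frac12\sum_{x,y}h(x)h(y)\nu_{x,y}$. Write $p_D(h;S)$ for the probability that it covers $S_n$. This probability factorizes over the components of $D$, and
\[
p_D(a_n(u);S)=P_D[M_S\le u].
\]
Extend $h$ harmonically and interpolate it piecewise linearly. Its \emph{profile} is
\[
f_h(x):=\sqrt{8\pi}\,h(nx)-4L+\log L .
\]
A square of side $r$ may be regarded as $\sq$ with $n$ replaced by $rn$. This adds $(4+o(1))\log(1/r)$ to the profile.

In the next lemma $N$ is one of our networks, $\varphi$ is its GFF pinned at $\rho$, and $D_n$ lies in $N$. We assume that there is a connected set of $O(n^{11/10})$ lattice vertices outside $D_n$ which contains $\partial D_n$, and also contains $F$ or meets the wired boundary. This holds in every application below.

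\begin{lem}[Markov property]\label{lem:markov}
Let $|u|\le\sqrt L$, and put $h:=a_n(u)-\varphi$ on $\partial D_n$. For large $n$, we have $h>0$ with probability at least $1-n^{-1/2}$. Moreover, for closed $S\subset D$,
\[
-n^{-1/2}\le E\,p_D(h^+;S)-P[M_S\le u]\le n^{-1/2}+\max_{x\in S_n}\Bigl(1-\frac{G_{D_n}(x,x)}{G_N(x,x)}\Bigr).
\]
For fixed sets, the maximum is $O(1/L)$.
\end{lem}

This is a version of the Markov property of loop soups \cite{We}. We prove it by a deconvolution similar to the one in \cite{AB}.

\medskip\noindent{\it Proof.}
We use the isomorphism theorem on cable graphs \cite{Lu,ALS}. For nonnegative boundary data, take the excursions above and an independent loop soup of intensity $1/2$. Their total occupation field has the law of half the square of the GFF with these boundary data.

Apply it to $N$ with value $a:=a_n(u)$ at $\rho$. We obtain an occupation field $\ell$ distributed as $(a-\varphi)^2/2$. Let $\widetilde D$ be $D_n$ together with its incident open cables. Write $\ell=\ell^{\rm in}+\ell^{\rm out}$, where $\ell^{\rm in}$ comes from the loops contained in $\widetilde D$. The two terms are independent, and $\ell=\ell^{\rm out}$ off $\widetilde D$. Let $\mathcal E$ be the event that every vertex of $\partial D_n$ is joined to $\rho$ in $\{\ell>0\}\setminus\widetilde D$. On the corresponding event for the field, $a-\varphi$ is positive on $\partial D_n$.

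Condition on $\ell$ off $\widetilde D$, and suppose that $\mathcal E$ holds. By the Markov property of the GFF and the isomorphism in $\widetilde D$, the field $\ell$ on $D_n$ is distributed as $\ell^{\rm in}$ plus an independent occupation field of excursions with data $\sqrt{2\ell}$. Divide by the Laplace transform of $\ell^{\rm in}$. It follows that $\ell^{\rm out}$ on $D_n$ has the law of this excursion field. Hence
\[
\bigl|P[\ell^{\rm out}>0\text{ on }S_n]-E\,p_D(h^+;S)\bigr|\le P[\mathcal E^c].
\]

If the excursions from $\rho$ cover $S_n$, then $\ell^{\rm out}>0$ on $S_n$. If they do not, choose a vertex $x\in S_n$ that they miss. The loops are independent of this choice. Those not contained in $\widetilde D$ visit $x$ with probability $1-(G_{D_n}(x,x)/G_N(x,x))^{1/2}$.

It remains to bound $P[\mathcal E^c]$. Since ${\rm Var}\,\varphi(x)\le L/2\pi+C$, we have $P[\varphi(x)>0.9a]\le n^{-1.62+o(1)}$. We take a union bound over the connected set in the assumption. A cable of conductance $c'$ with end values $v,v'>0$ contains a zero with probability $e^{-2c'vv'}$, independently over cables. So, if the field is at least $a/10$ on that set, then outside probability $e^{-cL^2}$ none of its lattice cables contains a zero. The same bound shows that some cable from $F$ to $\rho$ has no zero, since these cables have total conductance $c_0$. Thus $P[\mathcal E^c]\le n^{-1/2}$. \qed

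In Lemma \ref{lem:markov} the profile of $h$ is $u-2\Phi_n$, where $\Phi_n$ is the rescaled harmonic extension of $\sqrt{2\pi}\,\varphi$. For fixed sets, convergence of Green functions shows that $\Phi_n$ converges in law to $\Phi$ in (\ref{eq:GM}), locally uniformly together with its gradient. In the torus network the limit is $\Phi+\xi$, where $\xi$ comes from the last two terms of (\ref{eq:field}). The suprema of $|\Phi_n|$ on compact subsets of $D$ have uniform Gaussian tails.

\begin{lem}[Comparison]\label{lem:comp}
Let $B\subset{\rm int}\,B'$ be concentric closed parallelograms in $D$. Let $e_B$ be the least probability, over starting points on the inner boundary of $B'_n$, that SRW leaves $D_n$ before it hits $B_n$. Suppose $|f_h-u|\le\eta$ on $B'$. Then the unvisited subset of $B_n$ for the data $h$ lies stochastically between those for the constant data $a_n(u\pm2\eta/e_B)^+$.
\end{lem}

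For fixed sets $e_B\ge c$. If $D=\sq$, and $B,B'$ are squares of sides $r$ and $2r$, then $e_B\ge c/\log(1/r)$.

\medskip\noindent{\it Proof.}
Keep only the part of each excursion between its first and last visits to $B_n$. A path from $z$ to $z'$ then has intensity $e^h(z)e^h(z')$ times a weight not depending on $h$, where
\[
e^h(z):=\sum_{v\sim z}E_v[h(\text{exit point});\ \text{$D_n$ is left before $B_n$ is hit}].
\]
Put $g:=h-a_n(u)$, and stop the walk on the inner boundary of $B_n'$. From a point $v$ there, the expectation above with $g$ in place of $h$ equals
\[
g(v)-E_v[g(\text{hitting point of }B_n);\ \text{$B_n$ is hit first}].
\]
This is at most $2\eta/\sqrt{8\pi}$ in absolute value. The same expectation for the function $1$ is at least $e_B$. Hence $a_n(u-2\eta/e_B)e^1\le e^h\le a_n(u+2\eta/e_B)e^1$, and the three intensities are ordered. \qed

\section{Free energy of the torus}\label{sec:free}

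In this section we prove Theorem \ref{thm:gmc}. Put $b:=\gamma/2$ and $Q:=b+1/b$. After a rotation, $\Lambda=(\Z+\tau\Z)/\sqrt y$ with $\tau=x+iy$ and $y>0$. We first work on $\mathbb C/(2\pi\Z+2\pi\tau\Z)$, which has area $4\pi^2y$. Let $\mathcal M$ be the total mass of $\mathcal M_\gamma$ on this torus. Set
\[
q:=e^{2\pi i\tau},\qquad a_{rs}:=rb+\frac sb,\qquad l(z):=\frac{\Gamma(z)}{\Gamma(1-z)},\qquad\Psi:=\frac{\Gamma'}\Gamma .
\]
Until the last part of the proof, we assume that $b^2$ is a quadratic irrational. Then
\begin{equation}\label{eq:dio}
|jb+k/b|\ge\frac c{1+\min(|j|,|k|)},\qquad(j,k)\in\Z^2\setminus\{0\}.
\end{equation}
Constants in this section may depend on $b$ and $\tau$.

We recall the results that we use. The function $\Upsilon$ of \cite{ZZ} is entire of order two and real on $\R$. Its zeros are $-jb-k/b$ and $Q+jb+k/b$ for integers $j,k\ge0$, and the zero at $0$ is simple. It satisfies
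\begin{equation}\label{eq:ups}
\Upsilon(Q-z)=\Upsilon(z),\qquad\Upsilon(z+b^{\pm1})=l(b^{\pm1}z)\,b^{\pm(1-2b^{\pm1}z)}\,\Upsilon(z).
\end{equation}

The torus one-point formula of \cite{GKRV}, with insertion weight $2m\in(0,Q)$, cosmological constant one, and the DOZZ constant written out, is
\begin{equation}\label{eq:boot}
\begin{aligned}
&\Gamma\Bigl(\frac mb\Bigr)e^{2m^2w_\tau}\,E\Bigl[\Bigl(\int e^{2m\gamma G(0,z)}\mathcal M_\gamma(dz)\Bigr)^{-m/b}\Bigr]\\
&\quad=c_{\tau,b}\,\bigl(\pi l(b^2)b^{2-2b^2}\bigr)^{-m/b}\,\frac{\Upsilon'(0)\Upsilon(2m)}{\Upsilon(m)^2}\\
&\qquad\times\int_0^\infty e^{-\pi yp^2}\Bigl|\frac{\Upsilon(ip)}{\Upsilon(m+ip)}\Bigr|^2\,\Bigl|\cB_m\Bigl(\frac{Q^2+p^2}4\Bigr)\Bigr|^2dp .
\end{aligned}
\end{equation}
Here $w_\tau$ is the finite part of $G$ on the diagonal, and $c_{\tau,b}>0$ does not depend on $m$. The power series $\cB_m(h)\prod_{j\ge1}(1-q^j)^{-1}$ is the one-point Virasoro block with central charge $1+6Q^2$, external weight $m(Q-m)$ and internal weight $h$.

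As a power series in $q$, the block satisfies
\begin{gather}
\cB_m(h)=1+\sum_{r,s\ge1}\frac{q^{rs}R_{rs}}{h-h_{rs}}\,\cB_m(h_{rs}+rs),\qquad h_{rs}:=\frac{Q^2-a_{rs}^2}4,\label{eq:rec}\\
R_{rs}:=-\frac{m\,a_{rs}}2\prod_{\substack{-r<j\le r,\ -s<k\le s\\(j,k)\ne(0,0)}}\Bigl(1-\frac m{jb+k/b}\Bigr).\label{eq:res}
\end{gather}
This recursion was proposed in \cite{Pog} and derived in \cite{FL,HJS}. The norm formula that enters the residues is proved in \cite{Ya}.

\begin{lem}\label{lem:block}
As $m\downarrow0$, uniformly in $p\in\R$,
\[
\cB_m\Bigl(\frac{Q^2+p^2}4\Bigr)=1+mB(p)+O(m^2),\qquad B(p):=-2\sum_{r,s\ge1}q^{rs}\frac{a_{rs}}{a_{rs}^2+p^2}.
\]
\end{lem}
{\it Proof.}
We claim that $\sum|jb+k/b|^{-1}\le Crs$, where the sum is over the pairs in (\ref{eq:res}). The pairs with $|jb+k/b|\ge b/2$ contribute at most $8rs/b$. Among the other pairs, each $j$ and each $k$ occurs at most once. So there are at most $2\min(r,s)$ of them, and each contributes at most $C\min(r,s)$ by (\ref{eq:dio}). This proves the claim. It follows that
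\[
|R_{rs}|\le Cm\,rs\,e^{Cmrs},\qquad|R_{rs}+ma_{rs}/2|\le Cm^2(rs)^2e^{Cmrs}.
\]

Iterating (\ref{eq:rec}) writes $\cB_m-1$ as a sum over finite sequences of pairs $(r,s)$. The first denominator is $(p^2+a_{rs}^2)/4\ge1$. Each later one has the form
\[
h_{rs}+rs-h_{r's'}=\tfrac14\bigl((r'+r)b+(s'-s)/b\bigr)\bigl((r'-r)b+(s'+s)/b\bigr).
\]
By (\ref{eq:dio}), its modulus is at least $c/(rsr's')$. Hence the sequences of length $d$ contribute at most $\vartheta^d$ in absolute value, where
\[
\vartheta:=Cm\sum_{r,s\ge1}(rs)^3e^{Cmrs}|q|^{rs}=O(m).
\]
Thus the series converges absolutely for small $m$, and the sequences with $d\ge2$ give $O(m^2)$. Those with $d=1$ give $mB(p)+O(m^2)$. \qed

\begin{lem}\label{lem:pole}
We have $E\log\mathcal M=\log(\pi l(b^2))-\gE+J$, where
\[
J:=\pi b\sqrt y-4b\sqrt y\int_0^\infty e^{-\pi yp^2}\re\Bigl(b\Psi(1+ibp)+\frac1b\Psi\Bigl(1+\frac{ip}b\Bigr)+B(p)\Bigr)dp .
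\]
\end{lem}
{\it Proof.}
Let $Y_m$ be the random integral in (\ref{eq:boot}). Fix a small $m_0>0$. Since $G$ is bounded below, $c\mathcal M\le Y_m\le\mathcal M+Y_{m_0}$ for $m\le m_0$, and $Y_m\to\mathcal M$ almost surely. The variable $Y_{m_0}$ is integrable and $\mathcal M$ has all negative moments. By dominated convergence, the left side of (\ref{eq:boot}) is
\begin{equation}\label{eq:left}
\frac bm\Bigl(1-\frac mb(\gE+E\log\mathcal M)+o(m)\Bigr).
\end{equation}

In the strip $|\re z|<b$, write $\Upsilon(z)=\Upsilon'(0)ze^{\omega(z)}$ with $\omega(0)=0$. Hadamard's product gives $|\omega'(z)|\le C(1+|z|^2)$ for $|\re z|\le b/2$. We have
\[
\frac{\Upsilon'(0)\Upsilon(2m)}{\Upsilon(m)^2}=\frac2m(1+O(m^2)).
\]
The integrand in (\ref{eq:boot}) equals $e^{-\pi yp^2}\frac{p^2}{p^2+m^2}k_m(p)$, where
\[
k_m(p):=e^{-2\re(\omega(m+ip)-\omega(ip))}\,|\cB_m|^2 .
\]
By Lemma \ref{lem:block}, $(k_m(p)-1)/m$ converges to $2\re(B(p)-\omega'(ip))$, and it is bounded by $C(1+p^2)e^{Cmp^2}$. Since $\int_0^\infty e^{-\pi yp^2}\frac{m^2}{p^2+m^2}dp=\frac{\pi m}2+o(m)$, the integral is
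\begin{equation}\label{eq:right}
\frac1{2\sqrt y}\Bigl(1-\pi\sqrt y\,m+4\sqrt y\,m\int_0^\infty e^{-\pi yp^2}\re\bigl(B(p)-\omega'(ip)\bigr)dp+o(m)\Bigr).
\end{equation}

Apply both shift relations in (\ref{eq:ups}) to $\Upsilon(-z)=\Upsilon(z+b+1/b)$. This gives
\[
e^{\omega(-z)-\omega(z)}=b^{2z(1/b-b)}\,\frac{\Gamma(1+bz)\Gamma(1+z/b)}{\Gamma(1-bz)\Gamma(1-z/b)} .
\]
The logarithmic derivative at $z=ip$ yields
\[
-\re\omega'(ip)=\Bigl(\frac1b-b\Bigr)\log b+b\re\Psi(1+ibp)+\frac1b\re\Psi\Bigl(1+\frac{ip}b\Bigr).
\]
Insert this in (\ref{eq:right}). To first order, the term with $\log b$ cancels the factor $(b^{2-2b^2})^{-m/b}$ in (\ref{eq:boot}). The coefficients of $1/m$ on the two sides of (\ref{eq:boot}) must agree, which eliminates $c_{\tau,b}$. Comparing the next coefficient with (\ref{eq:left}) proves the lemma. \qed

\begin{lem}\label{lem:sum}
With $\beta=b^2$,
\[
\int_0^\infty\Bigl(\Theta_\Lambda(t)-1-\frac1t\Bigr)\frac{\beta\,dt}{1+\beta t}=J-(1+\beta)(\gE+\log4\pi y)-(1-\beta)\log\beta .
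\]
\end{lem}
{\it Proof.}
Poisson summation in the first lattice coordinate gives
\begin{equation}\label{eq:poisson}
\Theta_\Lambda(t)=\sqrt{y/t}\sum_{r,s\in\Z}e^{2\pi irsx}e^{-\pi y(r^2/t+s^2t)} .
\end{equation}
For real $r,s\ge0$, put
\[
I_{rs}:=\int_0^\infty\sqrt{y/t}\;e^{-\pi y(r^2/t+s^2t)}\frac{\beta\,dt}{1+\beta t}.
\]
Substituting $t=v^2$, we get
\[
I_{rs}=2b\sqrt y\,e^{-2\pi rsy}\int_0^\infty e^{-\pi y(sv-r/v)^2}\,d\arctan(bv).
\]
In particular $I_{00}=\pi b\sqrt y$. For $r,s>0$, let $v_\pm>0$ solve $sv-r/v=\pm p$. Then $v_+v_-=r/s$ and $v_+-v_-=p/s$, so
\[
\arctan(bv_+)-\arctan(bv_-)=\arctan(p/a_{rs}).
\]
Consequently
\begin{equation}\label{eq:Irs}
I_{rs}=2b\sqrt y\,e^{-2\pi rsy}\int_0^\infty e^{-\pi yp^2}\frac{a_{rs}}{a_{rs}^2+p^2}\,dp .
\end{equation}
This also holds if exactly one of $r,s$ is zero, by the substitution $p=sv$ or $p=r/v$.

By (\ref{eq:Irs}), the terms of (\ref{eq:poisson}) with $rs\ne0$ can be integrated one by one. They contribute
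\[
4\sum_{r,s\ge1}\cos(2\pi rsx)I_{rs}=-4b\sqrt y\int_0^\infty e^{-\pi yp^2}\re B(p)\,dp .
\]

We group the terms with $s=0\ne r$ with the constant $-1$, which equals $-2\sqrt{y/t}\int_0^\infty e^{-\pi yr^2/t}dr$. Comparing the $r$th term with the integral over $[r-1,r]$ gives differences of one sign. By monotone convergence, this group contributes
\[
2\lim_{k\to\infty}\Bigl(\sum_{r=1}^kI_{r0}-\int_0^kI_{r0}\,dr\Bigr).
\]
For $z>0$,
\[
\sum_{r=1}^k\frac r{r^2+z^2}-\int_0^k\frac{r\,dr}{r^2+z^2}\longrightarrow\log z-\re\Psi(1+iz),
\]
and the left side is bounded by $C(1+|\log z|)$. So by (\ref{eq:Irs}) the contribution is
\[
4\sqrt y\int_0^\infty e^{-\pi yp^2}\bigl(\log(p/b)-\re\Psi(1+ip/b)\bigr)dp .
\]
In the same way, the terms with $r=0\ne s$, grouped with $-1/t$, contribute
\[
4\beta\sqrt y\int_0^\infty e^{-\pi yp^2}\bigl(\log(bp)-\re\Psi(1+ibp)\bigr)dp .
\]
Add these three contributions to $I_{00}$, and use
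\[
4\sqrt y\int_0^\infty e^{-\pi yp^2}\log p\,dp=-\gE-\log4\pi y .
\]
This proves the identity. \qed

\noindent{\it Proof of Theorem \ref{thm:gmc}.}
By scaling, $\mathcal M$ has the law of $(4\pi^2y)^{1+\beta}\mathcal M_\gamma(\T_\Lambda)$. Hence Lemmas \ref{lem:pole} and \ref{lem:sum} give (\ref{eq:sub}) when $\beta$ is a quadratic irrational.

Let $w$ be the finite part of $G$ on the diagonal of $\T_\Lambda$. By Kahane's convexity inequality, $E\log(e^{-\gamma^2w/2}\mathcal M_\gamma(\T_\Lambda))$ is nonincreasing in $\gamma$. A monotone function on an open interval that agrees with a continuous function on a dense set agrees with it everywhere. This proves (\ref{eq:sub}) for all $\gamma\in(0,2)$.

Now subtract $\log(2-\gamma)$ from (\ref{eq:sub}) and let $\gamma\uparrow2$. By (\ref{eq:gmc}) and Lemma \ref{lem:ui}, the left side tends to $E\log Z_\Lambda(\T_\Lambda)$. On the right side, $(2-\gamma)\Gamma(1-\beta)\to1$. At $\beta=1$, the substitution $t\mapsto1/t$ shows that the integrals over $(0,1)$ and $(1,\infty)$ are equal. Their sum is therefore $\cH(\Lambda)-2\log2$, and (\ref{eq:crit}) follows. \qed

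\section{Cover time of a subset}\label{sec:subset}

In this section we prove Proposition \ref{prop:law}(i). We first bound from below the probability that a small cell is not covered. Lemma \ref{lem:LS} then shows that, in a wired domain, this bound loses nothing when summed over the cells. Finally we pass to the torus by absolute continuity.

We begin by converting Lemma \ref{lem:LS} to the time spent at the root.

\begin{lem}\label{lem:wired}
Let $D$ be an open parallelogram, $S\subset D$ a polygonal set, and $\lambda:=\kappa e^{-u}$. Uniformly for bounded $u$,
\[
E\Bigl[\frac{Z_D(S)}{Z_D(D)}\bigl(1-e^{-\lambda Z_D(D)}\bigr)\Bigr]-o(1)\le P_D[M_S>u]\le E\bigl[1-e^{-\lambda Z_D(D)}\bigr]+o(1).
\]
\end{lem}
{\it Proof.}
By monotonicity it suffices to treat fixed $u$. Attach a corridor of width $w$ and length $w^{-2}$ to $D$, perpendicularly at the midpoint of a side. Call the new polygon $D'$. It has area at least $1/w$ and lies in an infinite strip that does not depend on $w$. Hence ${\rm Var}\,\xi_{D'}\le Cw$.

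Run the wired walk of $D'$ until it has spent time $t=a_n(u)^2/2$ at the root. The time spent in $D'_n$ has mean $|D'_n|t$ and variance $2t\sum_{x,y}G_{D'_n}(x,y)\le Ctn^2|D'_n|$. After division by $|D'_n|L$, the variance is at most $Cw$. If $M_S>u$, then $D'_n$ is not yet covered. Conversely, $M_S>u$ if $D'_n$ is not yet covered and its last vertex lies in $S_n$. So Lemma \ref{lem:LS} gives both bounds with $D'$ in place of $D$, up to errors that vanish as $n\to\infty$ and then $w\to0$.

As $w\to0$, the field $\Phi$ in (\ref{eq:GM}) tends to $0$ in probability, locally uniformly in $D$. Fix $\varepsilon>0$. By Lemmas \ref{lem:markov} and \ref{lem:comp}, for small $w$ and large $n$,
\[
P_{D'}[M_S>u+\varepsilon]-\varepsilon\le P_D[M_S>u]\le P_{D'}[M_S>u-\varepsilon]+\varepsilon .
\]
It remains to show that $(Z_{D'}(S),Z_{D'}(D'))\to(Z_D(S),Z_D(D))$ in probability. On compact subsets of $D$, convergence follows from (\ref{eq:GM}). A Whitney square $B$ of $D'$ of side $r$ satisfies $E[Z_{D'}(B)^{7/8}]\le Cr^{7/2}$, by (\ref{eq:GM}), (\ref{eq:tail}), scaling and Koebe's theorem. For dyadic $r$, there are $O(1/r)$ such squares meeting $D$, and $O(w^{-2}/r)$ others, which occur only for $r\le w$. So the mass of $D'\setminus\{z:{\rm dist}(z,D^c)\ge\delta\}$ has moment of order $7/8$ at most $C(\delta^{5/2}+w^{1/2})$. This suffices. \qed

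Fix $\delta\in(0,1/10)$. For boundary data $h\ge0$ on $\partial\sq_n$, put
\[
\mathsf y(h):=-\log p_\sq(h;\sq^\delta),\qquad
\mathsf z(h):=-\log E\exp\Bigl(-\kappa\int_{\sq^\delta}e^{-f_h}dZ_\sq\Bigr).
\]
Call $h$ \emph{$(A,u_0)$-good} if $f_h$ is $A$-Lipschitz on $\sq^{\delta/2}$ and is at least $u_0$ at the center of $\sq$.

\begin{lem}\label{lem:cell}
For all $\delta,A,\varepsilon$ there is $u_0$ such that $\mathsf y(h)\ge(1-\varepsilon)\mathsf z(h)-o(1)$ as $n\to\infty$, uniformly over $(A,u_0)$-good $h$.
\end{lem}
{\it Proof.}
Let $u$ be the value of $f:=f_h$ at the center. Write $o_u(1)$ for terms that vanish as $u\to\infty$. The functions $f-u$ lie in a compact subset of $C(\sq^\delta)$. Hence (\ref{eq:tail}) gives, uniformly,
\begin{equation}\label{eq:zasym}
\mathsf z(h)=(1+o_u(1))\,\kappa u\int_{\sq^\delta}e^{-f}\varrho .
\end{equation}
This tends to zero as $u\to\infty$, so we may restrict $u$ to a bounded interval $[u_0,u_1]$.

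Fix $\eta>0$. Choose finitely many disjoint closed squares $B_j\subset\sq^\delta$, of side $r$ and with centers $x_j$, which leave out an area at most $\eta$. Take $r$ so small that the shift in Lemma \ref{lem:comp}, which is $O(Ar\log(1/r))$, is at most $\eta$. Let $\mathcal U_j$ be the event that the excursions with data $h$ do not cover $(B_j)_n$. By Lemmas \ref{lem:comp}, \ref{lem:wired} and (\ref{eq:tail}),
\begin{equation}\label{eq:one}
P[\mathcal U_j]\ge(1-o_u(1))\,\kappa u\,e^{-f(x_j)-\eta}\int_{B_j}\varrho-o(1).
\end{equation}

For $j\ne k$, Lemma \ref{lem:comp} gives
\[
P[\mathcal U_j\cap\mathcal U_k]\le P_\sq[M_{B_j}>u-C,\ M_{B_k}>u-C].
\]
Surround $B_j$ and $B_k$ by disjoint open squares, and apply Lemma \ref{lem:markov} to $B_j$, $B_k$ and $B_j\cup B_k$. By inclusion and exclusion, the last probability is, up to $o(1)$, the mean of a product of two conditional probabilities of not covering. Let $\|\Phi_n\|$ be the supremum of $|\Phi_n|$ on a compact neighborhood of $B_j\cup B_k$ inside these squares. By Lemma \ref{lem:comp}, the upper bound of Lemma \ref{lem:wired}, and $E[Z_\sq(\sq)^{3/4}]<\infty$, each factor is at most $Ce^{-\frac34(u-C\|\Phi_n\|)}+o(1)$. Therefore
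\begin{equation}\label{eq:two}
P[\mathcal U_j\cap\mathcal U_k]\le Ce^{-3u/2}+o(1),
\end{equation}
where $C$ does not depend on $u$.

Finally,
\[
\mathsf y(h)\ge1-p_\sq(h;\sq^\delta)\ge\sum_jP[\mathcal U_j]-\sum_{j<k}P[\mathcal U_j\cap\mathcal U_k].
\]
Compare (\ref{eq:one}) and (\ref{eq:two}) with (\ref{eq:zasym}), taking first $\eta$ small and then $u_0$ large. \qed

Let $S\subset D$ be as in the definition of a small set. Fix $u$ and put $\lambda:=\kappa e^{-u}$. Take any translate of the square grid of mesh $1/K$. Let $\sq_i$ be its open cells whose closures lie in $D$, and let $S^i\subset\sq_i$ be the copy of $\sq^\delta$. In the wired network of $D$, or in the torus network, let $h_i$ be the restriction of $(a_n(u)-\varphi)^+$ to the boundary of the $i$th lattice cell. Regard this cell as $\sq_{n/K}$, and put $\mathsf y_i:=\mathsf y(h_i)$ and $\mathsf z_i:=\mathsf z(h_i)$. With probability tending to one, the profiles are the rescaled restrictions of
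\begin{equation}\label{eq:profile}
u+4\log K-2\Phi_n+o(1).
\end{equation}

\begin{lem}\label{lem:equal}
In the wired network of $D$, we have $\sum_i|\mathsf y_i-\mathsf z_i|\to0$ in probability as $n\to\infty$, $K\to\infty$, $\delta\to0$ in this order, whichever translates of the grid are used.
\end{lem}
{\it Proof.}
Fix $A,\varepsilon$, and take $u_0$ from Lemma \ref{lem:cell}. Put $\mathsf z'_i:=(1-\varepsilon)\mathsf z_i$ if $h_i$ is $(A,u_0)$-good, and $\mathsf z'_i:=0$ otherwise. Then
\begin{equation}\label{eq:order}
\mathsf y_i\ge\mathsf z_i'-o(1),\qquad\mathsf z_i\ge\mathsf z_i' .
\end{equation}
Let $\Phi$ be the continuum field in (\ref{eq:GM}) for the cells of $D$. Let $\Sigma$ be the union of those $S^i$ whose limiting profile satisfies both conditions of goodness strictly. By Lemmas \ref{lem:markov} and \ref{lem:wired}, by (\ref{eq:GM}) and (\ref{eq:profile}), and by scaling,
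\begin{gather}
\min\bigl(Ee^{-\sum\mathsf y_i},\,Ee^{-\sum\mathsf z_i}\bigr)\ge Ee^{-\lambda Z_D(D)}-o(1),\label{eq:lower}\\
Ee^{-\sum\mathsf z'_i}\le Ee^{-\lambda Z_D(\Sigma)}+C\varepsilon+o(1).\label{eq:upper}
\end{gather}

Let $\mu:=Z_D/Z_D(D)$. We show that $\mu(\Sigma)\to1$ in probability as $K\to\infty$, $A\to\infty$, $\delta\to0$. There are three parts of $D\setminus\Sigma$ to consider.

First, $D\setminus\bigcup S^i$ has area $O(\delta+1/K)$. The finite measure $E\mu$ is absolutely continuous, so this set has small expected $\mu$-mass.

Second, at the center of a cell ${\rm Var}\,\Phi\le\log K+C$. The Gaussian tail bound shows that the limiting profile there is at most $u_0$ with probability $O(K^{-2}(\log K)^{-1/2})$. With probability tending to one, this happens in no cell.

Third, consider cells with a large Lipschitz constant. Let $z$ lie in the copy of $\sq^{\delta/4}$ in $\sq_i$, and let $Y:=K^{-1}\partial\Phi(z)$, where $\partial$ is a coordinate derivative. The function
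\[
g:={\rm Cov}(Y,X_D(\cdot))=K^{-1}\partial_z\bigl(G_D(z,\cdot)-G_{\sq_i}(z,\cdot)\bigr)
\]
is bounded by a constant $C_\delta$. Outside $\sq_i$ this follows from $|\nabla_zG_D(z,z')|\le C/|z-z'|+C/{\rm dist}(z,D^c)$, and inside from the maximum principle. Since $g$ is harmonic in $\sq_i$, also ${\rm Var}\,Y=K^{-1}\partial g(z)\le C_\delta$. Weighting by $e^{\pm Y}$ shifts $X_D$ by $\pm g$, which changes $\mu$ by a bounded factor. Hence
\[
E[\mu(S^i)e^{\pm Y}]\le C_\delta\,E\mu(S^i).
\]
By the mean value property, the Lipschitz constant $A_i$ of the profile on $\sq^{\delta/2}$ is at most $C_\delta$ times the average of $|Y|$ over $z$ and $\partial$. Thus $E\sum_i\mu(S^i)A_i\le C_\delta$. The cells with $A_i\ge A$ therefore have expected mass at most $C_\delta/A$. This proves the claim on $\mu(\Sigma)$.

By (\ref{eq:order})--(\ref{eq:upper}), both $E|e^{-\sum\mathsf z'_i}-e^{-\sum\mathsf y_i}|$ and $E|e^{-\sum\mathsf z'_i}-e^{-\sum\mathsf z_i}|$ vanish as $n\to\infty$, $K\to\infty$, $A\to\infty$, $\varepsilon\to0$, $\delta\to0$. The sums $\sum\mathsf z'_i\le\sum\mathsf z_i$ are tight. Indeed, in the limit $n\to\infty$ we have $e^{-\sum\mathsf z_i}\ge E[e^{-\lambda Z_D(D)}\mid\Phi]$, and conditional expectations of a fixed positive variable are uniformly bounded away from zero in probability. So $\sum(\mathsf y_i-\mathsf z'_i)$ and $\sum(\mathsf z_i-\mathsf z'_i)$ tend to zero in probability. Together with (\ref{eq:order}), this proves the lemma. \qed

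\noindent{\it Proof of Proposition \ref{prop:law}(i).}
Let $\chi$ be a smooth function with compact support in $D$ that equals one on a neighborhood $O$ of $S$. On $D_n$, the GFF of the torus network is the wired GFF plus an independent harmonic function. The product of this function with $\chi(\cdot/n)$ has Dirichlet energy bounded in probability. Apply the Cameron--Martin formula and the Cauchy--Schwarz inequality. We find that events depending on the field in $O_n$ which have small probability in the wired network also have small probability in the torus network, uniformly in $n$.

Let $I$ be either the set of cells contained in $S$ or the set of cells meeting $S$. For large $K$ their closures lie in $O$. By Lemma \ref{lem:equal}, $\sum_{i\in I}|\mathsf y_i-\mathsf z_i|\to0$ in probability in the torus network too. Put $S^I:=\bigcup_{i\in I}S^i$. By Lemma \ref{lem:markov}, (\ref{eq:GM}) and (\ref{eq:profile}),
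\[
P[M_{S^I}\le u]-E\exp\bigl(-\lambda e^{2\xi}Z_\Lambda(S^I)\bigr)\to0
\]
as $n\to\infty$, $K\to\infty$, $\delta\to0$. The area of the symmetric difference of $S$ and $S^I$ tends to zero. So we may replace $Z_\Lambda(S^I)$ by $Z_\Lambda(S)$.

The first choice of $I$ gives the required upper bound on $P[M_S\le u]$. For the lower bound, translate the grid by $3j\delta K^{-1}(1,1)$ for $0\le j<\lfloor1/(3\delta)\rfloor$, and use the second choice of $I$. A vertex of $S_n$ lies outside $S^I_n$ for at most two values of $j$. Hence, for some $j$, the last visited vertex of $S_n$ lies outside $S^I_n$ with probability at most $12\delta$. For this $j$,
\[
P[M_S\le u]\ge P[M_{S^I}\le u]-12\delta ,
\]
which completes the proof. \qed

\appendix
\section{Excursion length}\label{sec:length}

\noindent{\it Proof of Proposition \ref{prop:clock}.}
Let $\Delta$ be the generator of the continuous time walk on $V_n$. By the torus Green function bounds, the equation $\Delta g=1_W-|W|/n^2$ has a solution with $|g|\le Cn^2$. So for every integrable, possibly randomized, stopping time $T$,
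\begin{equation}\label{eq:time}
E[\text{time spent off $W$ up to }T]=\frac{|V_n\setminus W|}{n^2}\,ET+O(n^2).
\end{equation}
Mark each excursion through $W$ from $x\in F$ to $y\in F$ independently with probability $c_0|F|^{-2}/\mathsf k(x,y)$. The marked excursions are the visits to $\rho$ in the torus network.

Let $E_F$ refer to a uniform start on $F$, and let $T_S$ be the continuous cover time of $S_n$. The excursions from $\rho$ form a Poisson process for which $\sigma_S$ is a stopping time. Per unit of time at $\rho$, they spend mean time one at each vertex. By Wald's identity, the mean time spent in $V_n\setminus W$ up to the end of the excursion that completes the covering is $|V_n\setminus W|E\sigma_S$. By (\ref{eq:green}), the part after the covering has mean $O(n^2)$. Thus (\ref{eq:time}) gives
\[
E_FT_S=n^2E\sigma_S+O(n^2).
\]

From any start, the first marked excursion ends at a uniform point of $F$. It does so after mean time $O(n^2)$, by (\ref{eq:green}) and (\ref{eq:time}). Hence $E_{\rm unif}T_S\le E_FT_S+Cn^2$. The heat kernel at time $Cn^2$ is at least $1/(2n^2)$ everywhere. So there is also a randomized stopping time of mean $O(n^2)$ at which the walk is uniform, and $E_FT_S\le E_{\rm unif}T_S+Cn^2$. Finally $E_{\rm unif}\tau_S=4E_{\rm unif}T_S$, since the total jump rate is four. \qed

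\section{Tail estimates}\label{sec:tail}

Put $B:=\sq^{1/3}$ and $\theta_n(u):=P_\sq[M_B>u]$. By Lemma \ref{lem:wired}, there are $c_1>0$ and $u_1$ such that for large $n$,
\begin{equation}\label{eq:tight}
\theta_n(0)\ge c_1,\qquad\theta_n(u_1)\le1/4 .
\end{equation}

\noindent{\it Proof of Proposition \ref{prop:law}(ii).}
Consider either the torus network with the set $S$, or the wired network of $\sq$ with $S=B$. Divide a fixed square in $S$, of side $r$, into $k^2$ equal cells, where $2\le k\le n^{1/10}$. Put $n':=rn/k$.

On the copies of $\sq^{1/8}$ in the cells we have ${\rm Var}\,\Phi_n\le C\log k$. The functions $e^{\pm\Phi_n}$ are subharmonic in each cell. So their suprema on a copy of $\sq^{1/4}$ are at most $C$ times their averages on the copy of $\sq^{1/8}$. By Markov's inequality, $|\Phi_n|\le C\log k$ on all copies of $\sq^{1/4}$ outside an event of probability $1/k$. Lemma \ref{lem:comp} and the left inequality in Lemma \ref{lem:markov} now give, for $|u|\le\sqrt L$,
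\begin{equation}\label{eq:many}
P[M_S\le u]\le\bigl(1-\theta_{n'}(u+C_1\log k)\bigr)^{k^2}+\frac2k .
\end{equation}

Take $u=-C_1\log k$ in the torus network. By (\ref{eq:tight}),
\[
P[M_S\le-v]\le Ce^{-cv},\qquad0\le v\le\sqrt L .
\]
Since $M_S\ge-4L$, the negative part of $M_S$ has bounded second moment.

Next take $u=u_1$ and $k\ge8$ in the wired network. The left side of (\ref{eq:many}) is at least $3/4$, so $\theta_{n'}(u_1+C_1\log k)\le C/k^2$. We may choose $n'$ and $k$ first and put $n=3kn'$. After renaming $n'$, this shows that $\theta_n(v)\le Ce^{-cv}$ for $0\le v\le\sqrt L$.

Return to the torus network. Cover $S$ by finitely many copies of $B$, each the middle part of an open square in $D$. Apply Lemmas \ref{lem:markov} and \ref{lem:comp} to each of them separately. We obtain
\[
P[M_S>v]\le Ce^{-cv}+\frac CL,\qquad0\le v\le(\log L)^2 .
\]
A vertex $x$ is unvisited at root time $t$ with probability $e^{-t/G_N(x,x)}$. So a union bound and (\ref{eq:green}) give $P[M_S>v]\le CLe^{-v/2}$ for all $v\ge0$. Using this for $v>(\log L)^2$, we see that the positive part of $M_S$ has bounded second moment. \qed

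\begin{lem}\label{lem:ui}
The variables $\log(\mathcal M_\gamma(\T_\Lambda)/(2-\gamma))$ are uniformly integrable as $\gamma\uparrow2$.
\end{lem}
{\it Proof.}
Let $e^{Y_\gamma}$ be $(2-\gamma)^{-1}$ times the mass of $B$ under the chaos of $X_\sq$ with parameter $\gamma$. As $\gamma\uparrow2$, $Y_\gamma$ converges in law to $\log Z_\sq(B)$. So there is $u_1$ with $P[|Y_\gamma|<u_1]\ge3/4$ for $\gamma$ near $2$.

Divide $B$ into $k^2$ cells. The Markov property of the GFF, scaling, and the continuum version of the above bound on the harmonic part give
\[
P[Y_\gamma\le u]\le P[Y_\gamma\le u+C_1\log k]^{k^2}+\frac1k ,
\]
with $C_1$ independent of $\gamma$, $u$ and $k\ge2$. The choices $u=u_1$ and $u=-u_1-C_1\log k$ show that $Y_\gamma$ has uniform exponential tails.

Cover $\T_\Lambda$ by the middle parts of finitely many embedded squares. By the Markov property and scaling, the logarithm of the normalized mass of each middle part differs from a copy of $Y_\gamma$ by at most $C+2\sup|\Phi|$. This supremum has Gaussian tails, and the lemma follows. \qed

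\end{document}
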